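\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\numberwithin{equation}{section}
\def\theTh{\Roman{section}.\arabic{Th}}
\def\theCo{\Roman{section}.\arabic{Co}}
\def\theProp{\Roman{section}.\arabic{Prop}}
\def\theLm{\Roman{section}.\arabic{Lm}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\vec H}
\newcommand{\bh}{\vec h}
\newcommand{\bp}{\vec\Phi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Os}{\mathcal{O}_*}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Regularity of Critical Varifolds of Curvature Energies\\ in and beyond Dimension Four}
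\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We study critical points of energies of the form
$$\int|\pi_{\vec n}d\bH|^2+\mathcal O(|\bh|^4)\:,$$
and of their higher-order analogues, in every dimension $n$ and every codimension. The critical points are integral varifolds, so no parametrisation is given. We prove that they are analytic, with universal estimates, wherever the area is close to that of a disc and the mean curvature is small in $L^{n,\infty}$, or merely in a Morrey space. No bound on the energy is required. In dimension four every point of density less than $2$ is regular, and this threshold is optimal. In higher dimensions the energy is supercritical, and the proof rests on an asymptotic monotonicity formula.}

\section{Introduction and Main Results}

The Willmore energy $\int|\bH|^2$ of a surface is the basic conformally invariant functional of submanifolds. Its Euler--Lagrange equation is critical, and Rivi\`ere \cite{Riv} used conservation laws to show that its weak solutions are smooth. In dimension four the corresponding functional is
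$$\mathcal E_A\;=\;\int\big(|\pi_{\vec n}d\bH|^2-|\bH\cdot\bh|^2+7|\bH|^4\big)\:,$$
where $\bh$ is the second fundamental form and $\bH$ is the mean curvature vector. It was found by Guven \cite{Guv} for hypersurfaces, and by Graham--Reichert \cite{GR} and Zhang \cite{Zha} in general.

Bernard \cite[Theorem I.1]{Ber} considered $\mathcal E_A$ perturbed by quartic expressions in the trace-free part of $\bh$. His theorem states that a non-degenerate critical immersion of class $W^{3,2}\cap W^{1,\infty}$, with $\bh$ small in $L^{4,2}$, is smooth. It bounds the curvature by $\|\bh\|_{L^4}+\|\pi_{\vec n}d\bH\|_{L^2}$, with a constant depending on the parametrisation. Bernard, Lan, Martino and Rivi\`ere \cite{BLMR} proved analyticity for all quartic perturbations. Lan \cite{Lan} extended this to the energies with principal part $\int|\nabla^{k-1}\bh|^2$ in dimension $2k$.

These results start from a Lipschitz parametrisation with uniformly elliptic metric, and they concern the one dimension in which the energy is scale invariant. The Dirichlet energy of the mean curvature is of interest in all dimensions \cite{CSV}. Above dimension four it is supercritical, and we know of no monotonicity formula for it. In this paper we remove both restrictions.

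We fix integers $k\ge2$ and $2\le n<m$, and consider, for $n$-dimensional submanifolds of $\R^m$,
\be\label{energy}
\mathcal E=\int L\,d\mu\:,\qquad L=|\nabla_\perp^{k-1}\bH|^2+R\quad\text{or}\quad L=|\nabla_\perp^{k-1}\bh|^2+R\:.
\ee
Here $R$ is any linear combination of complete contractions of at least four factors $\nabla_\perp^{j_i-1}\bh$, with $1\le j_i\le k$ and $\sum j_i=2k$. No sign is imposed on $R$. The energies of \cite{Ber,BLMR} have $k=2$, $n=4$, and those of \cite{Lan} have $n=2k$.

\subsection{Regularity of critical points}

Let $V$ be an integral $n$-varifold in an open subset of $\R^m$, with weight $\mu$ and support $\Sigma$. We assume that its first variation is represented by a mean curvature $\bH\in L^{2k}_{loc}(\mu)$. Let $P$ be the projection onto the tangent plane and $\nabla=PD$ the tangential gradient. Let $W^{1,s}_{loc}(V)$ be the local closure of the smooth functions in the $W^{1,s}$ norm, as in \cite{Men2}. We say that $V$ has {\it finite energy} if
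$$\nabla^{j-1}P\in W^{1,2k/j}_{loc}(V)\qquad\text{for}\quad 1\le j\le k\:.$$
For $k=2$ this means that $\bh\in L^4\cap W^{1,2}$ locally. As $L$ is a polynomial in $P,\nabla P,\ldots,\nabla^kP$, it is then locally integrable. We call $V$ {\it critical} if it has finite energy and $\mathcal E$ is stationary under every deformation $y\mapsto y+sX(y)$ with $X\in C_c^\infty$.

\begin{Th}\label{main}
Let $q\ge1$ be an integer. Let $p=1$ if $n\le 2k$, and let $2k<p\le n$ if $n>2k$. There is $\eps>0$, depending only on $n,m,L,p,q$, with the following property. Let $V$ be critical in $B_1\subset\R^m$, with $0\in\Sigma$ and multiplicity at least $q$ almost everywhere. Suppose that
\be\label{mass}
\mu(B_1)\;\le\;(1+\eps)\,q\,\omega_n
\ee
and
\be\label{morrey}
r^p\int_{B_r(y)}|\bH|^p\,d\mu\;\le\;\eps^p\big(r^n+\mu(B_r(y))\big)\qquad\text{for all}\quad B_r(y)\subset B_1\:.
\ee
Then $\Sigma\cap B_{1/2}$ is an embedded real-analytic submanifold, on which $V$ has multiplicity $q$. Moreover
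\be\label{est}
\sup_{\Sigma\cap B_{1/2}}|\nabla^j\bh|\;\le\;C_j\min\Big\{1\,,\int_{B_1}|\bh|\,d\mu\Big\}\qquad\text{for all}\quad j\ge0\:,
\ee
where $C_j$ depends only on $j,n,m,L,p,q$.
\end{Th}

If $p<n$, condition (\ref{morrey}) holds as soon as $\|\bH\|_{L^{n,\infty}(\mu)}$ is small. Thus, for critical varifolds, Allard's theorem \cite{All} holds at the endpoint exponent and below it. Without criticality even $C^1$ regularity fails at the endpoint; see \cite{BZ} for what survives when $n=2$. Observe that only $\bH$ has to be small, and that the size of the energy enters nowhere.

A point of $\Sigma$ is {\it regular} if, near it, $V$ is a constant multiple of an analytic submanifold.

\begin{Co}\label{cor1}
Let $V$ be critical.\\
(i) If $\bH\in L^n_{loc}(\mu)$, the regular points form a dense open subset of $\Sigma$.\\
(ii) If $\bh\in L^n_{loc}(\mu)$, every point of $\Sigma$ of lower density less than $2$ is regular.\\
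Both hypotheses hold automatically when $n\le2k$.
\end{Co}

For $n=4$, $k=2$, the next statement contains the regularity theorem of \cite{Ber}, with $L^4$ in place of $L^{4,2}$, universal constants, and no derivative of $\bH$ on the right-hand side.

\begin{Co}\label{cor2}
Let $\bp\in W^{k+1,2}\cap W^{1,\infty}(B^n,\R^m)$ be a critical point of $\mathcal E$ with uniformly elliptic induced metric. If $n>2k$, assume that $d\bp\in\mathrm{VMO}$ and $\bH\in L^n$. Then $\bp$ is locally a bi-Lipschitz parametrisation of an analytic submanifold. There are $\eps_0$ and $C_j$, depending only on $n,m,L$ (and $j$), such that on every relatively compact geodesic ball $\mathcal B_r$ with $\|\bh\|_{L^n(\mathcal B_r)}\le\eps_0$,
$$r^{j+1}\sup_{\mathcal B_{r/2}}|\nabla^j\bh|\;\le\;C_j\|\bh\|_{L^n(\mathcal B_r)}\:.$$
\end{Co}

\subsection{Optimality and method}

The integrand of $\mathcal E_A$ is at least quadratic in $\bH$ and its derivative. Hence every stationary varifold of finite energy is critical for it. The variety $\{w^2=\zeta^7\}\times\R^{n-2}\subset\mathbb C^2\times\R^{n-2}$ is an example with bounded curvature, and its branch points have density $2$. So the threshold in Corollary~\ref{cor1}(ii) is optimal. For $n=5$, the cone over the minimal product $S^2\times S^2\subset S^5$ is an example with $\bh\in L^{5,\infty}$ and with density $3/2$ at the vertex. So in (ii) one can replace neither $L^n$ by $L^{n,\infty}$ nor $\bh$ by $\bH$.

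For $n\le2k$, our hypotheses only express that $V$ is flat at all scales. We have not been able to decide whether this suffices for $n>2k$, that is, whether $p=1$ is allowed there too. Nor do we obtain partial regularity for $n>2k$ without an assumption on $\bH$.

The proof has two parts. In the first we test the equation with the Kirchhoff--Love displacement of plate theory, an ambient field which is an infinitesimal isometry along a plane. It takes over the role of the conservation laws of \cite{Riv,Ber}. It shows that the height over a plane is almost polyharmonic, with an error {\it linear} in the height. This gives regularity when the scale-invariant energy is small at all scales, which settles the case $n\le 2k$. For polyharmonic maps in supercritical dimension, see \cite{AP}.

In the second part we prove this smallness for $n>2k$. When the scale-invariant energy is large, the stress tensor is close to a divergence-free measure $T$ of trace $(n-2k)\nu$, where $\nu$ is the energy measure. The inequality $T\le\nu I$ yields monotonicity, as for the generalised varifolds of Ambrosio and Soner \cite{AS}. The difficulty is that this inequality can fail pointwise in the normal directions, while the tangent plane may turn without bound from scale to scale. We prove it by a convexity argument across scales (Lemma~\ref{sign}).

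\section{Proofs of Main Theorems}

We divide $\mu$ by $q$, and we put $d=n-2k$. Constants $C$ depend only on $n,m,L,p,q$, and further dependence is shown by subscripts. We give $\nabla^jP$ the {\it weight} $j$, and set
$$e'=\sum_{j=1}^{k-1}|\nabla^jP|^{2k/j},\quad \ell=\tfrac12|\nabla^kP|^2,\quad e=e'+2\ell,\quad E(A)=\int_Ae\,d\mu,\quad \Theta(y,r)=\frac{E(B_r(y))}{r^d}\:.$$
The symbol $\Os$ stands for a function bounded by $\eta e+C_\eta e'$ for every $\eta>0$. Other conventions are listed in the Appendix.

\subsection{The stress tensor and flatness}

By Lemma~\ref{normal} we may assume that $L=\ell+R$. Here $R$ is an $O(m)$-invariant polynomial of weight $2k$, each monomial of which contains a factor $\nabla^jP$ with $1\le j<k$. Each such monomial has at least three factors of positive weight, and $R=\Os$.

\begin{Prop}\label{stress}
There are $O(m)$-equivariant polynomials $S_j$ in $P,\ldots,\nabla^kP$, of weight $2k+1-j$, such that every critical varifold satisfies
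\be\label{EL}
\int\sum_{j=1}^{k+1}S_j\cdot D^jX\,d\mu=0\qquad\text{for all}\quad X\in C_c^\infty\:.
\ee
The matrix $S:=S_1$ is symmetric. With $N=I-P$, and for unit tangent vectors $\xi$,
\be\label{alg}
\mathrm{tr}\,S=d\,\ell+\Os\:,\qquad S\cdot N=2\ell+\Os\:,\qquad S(\xi,\xi)\le\ell+\Os\:.
\ee
\end{Prop}
\pf The variations under $y+sX$ are
$$\dot P=N\,DX\,P+(N\,DX\,P)^T,\qquad(\nabla f)^{\textstyle\cdot}=\nabla\dot f+(\dot P-P\,DX^T)\nabla f,\qquad (d\mu)^{\textstyle\cdot}=P\cdot DX\,d\mu\:.$$
So the variation of $L\,d\mu$ has the stated form. Differentiation under the integral is allowed, since all terms are bounded by $C_X(1+e)$.

Linear fields $X$ determine $S$. Rotations show that $S$ is symmetric, and dilations give $\mathrm{tr}\,S=dL$. For the rest, Lemma~\ref{jets} lets us work at the origin of a smooth graph with $u(0)=0$, $Du(0)=0$. There $\ell=|D^{k+1}u|^2+\Os$. The field $Ny$ replaces $u$ by $(1+s)u$, which gives the second identity. The field $(\xi\cdot y)\xi$ stretches the domain in the direction $\xi$, which gives
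$$S(\xi,\xi)=|D^{k+1}u|^2-2(k+1)|\partial_\xi D^ku|^2+\Os\:.$$
\qed

For $y\in\Sigma$, let $r\beta(y,r)$ be the least $t$ such that $\Sigma\cap B_r(y)$ lies within distance $t$ of an $n$-plane through $y$. Let $P_{y,r}$ be the projection onto the direction of an optimal plane. We call $B_r(y)$ {\it $\delta$-flat} if
$$\beta(y,r)\le\delta\:,\qquad\Big|\frac{\mu(B_r(y))}{\omega_nr^n}-1\Big|\le\delta\:,\qquad r^{p-n}\int_{B_r(y)}|\bH|^p\,d\mu\le\delta^p\:.$$

\begin{Lm}\label{flat}
Let $\delta>0$. If (\ref{mass}) and (\ref{morrey}) hold with $\eps$ small enough, then $B_r(y)$ is $\delta$-flat for all $y\in\Sigma\cap B_{3/4}$ and $r\le1/8$.
\end{Lm}
\pf We use Allard's compactness and regularity theorems \cite{All,Sim}. First, (\ref{morrey}) alone implies that $\mu(B_r(y))\ge\frac12\omega_nr^n$ whenever $y\in\Sigma$ and $B_r(y)\subset B_1$. Indeed, it suffices to consider points $y$ of density at least $1$. If the claim fails along a sequence $\eps\to0$, rescale by the smallest radius at which the mass ratio is at most $\frac12$. The limit is stationary, has density at least $1$, contains $0$ in its support, and has mass at most $\frac12\omega_n$ in $B_1$. This contradicts the monotonicity of area. In particular, supports converge in the arguments below.

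As $\eps\to0$, the varifold subconverges to a stationary one of mass at most $\omega_n$, that is, to a unit disc. This proves the lemma for $r$ in any fixed compact subinterval of $(0,1/8]$. Next, let $\eps_1$ be the constant of Allard's regularity theorem, and assume $\delta\le\eps_1$. Applying that theorem to the stationary limits, we find $\theta=\theta(\delta)$ with the following property for small $\eps$: if $B_r(y)$ has mass ratio at most $1+\eps_1$, then $B_{\theta r}(y)$ is $\delta$-flat. We iterate, starting from $r\in[\theta/8,1/8]$. \qed

Call a ball {\it admissible} if it is centred on $\Sigma$ and contained in $B_1$. After rescaling, we work under the following assumption, with $\delta$ small. It is inherited by all admissible balls.
\be\label{F}
V\text{ is critical in }B_1,\quad 0\in\Sigma,\quad E:=E(B_1)<\infty,\quad\text{all admissible balls are $\delta$-flat.}
\ee
By the mass bounds, $\Sigma$ is not close to an $(n-1)$-plane in any admissible ball. Hence, for admissible balls $B_s(y')\subset B_r(y)$ of comparable radii,
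\be\label{planes}
\beta(y',s)+|P_{y',s}-P_{y,r}|\;\le\;C\beta(y,r)\:.
\ee
Also $P_{y,r}\to P(y)$ as $r\to0$, for almost every $y$. We choose coordinates $y=(x,z)\in\R^n\times\R^{m-n}$ in which $P_0:=P_{0,1}$ is the projection onto $\R^n$. We write $\tau=|P-P_0|$, and we let $\beta\in(0,\delta]$ be an upper bound for $|z|$ on $\Sigma\cap B_1$.

\subsection{Two test fields}

Both tests exploit the reflection $z\mapsto-z$. The error terms are {\it remainders} of order $2$ or $3$, as defined and estimated in Section~\ref{interp}.

\begin{Lm}\label{cacc}
Under (\ref{F}), for every $\eta>0$,
$$E(B_{1/8})\;\le\;(\eta+C\beta)E+C_\eta\Big(\int_{B_{1/2}}\tau e\,d\mu+\beta^2\Big)\:.$$
\end{Lm}
\pf Take $X=\chi\cdot(0,z)$ in (\ref{EL}), where $\chi$ is a radial cut-off function supported in $B_{1/4}$ and equal to $1$ on $B_{1/8}$. By (\ref{alg}),
$$S\cdot DX=2\chi\ell+\chi\,\Os+\mathcal O\big((\tau+\beta)e\big)\:.$$
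On the graph of $tu$, the sum $\sum_{j\ge2}S_j\cdot D^jX$ is even in $t$ and vanishes at $t=0$. Its weight is at most $2k-1$, so it is a remainder of order $2$. We conclude by Lemma~\ref{rem}, and by Lemma~\ref{lower} with $\tilde P=P_0$. \qed

We combine this with a standard absorption argument \cite{Sim2}. There is $\eta_0>0$ such that, for all admissible balls at once,
\be\label{absorb}
\Theta(y,r/8)\le\eta_0\Theta(y,r)+\gamma\qquad\text{implies}\qquad\Theta(y,r/2)\le C\gamma\:.
\ee
To see this, let $A$ be the supremum of $r^{\max(0,-d)}E(B_r(y))$ over all admissible $B_{2r}(y)$. It is finite. Covering $\Sigma\cap B_r(y)$ by balls of radius $r/16$ gives $A\le C\eta_0A+C\gamma$. This proves (\ref{absorb}) for $B_1$, and the general case follows by scaling.

For $\varphi\in C_c^\infty(B^n_{1/4},\R^{m-n})$, consider the Kirchhoff--Love field
$$X_\varphi(x,z)=\big(-D\varphi(x)^Tz\,,\,\varphi(x)\big)\:,$$
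cut off in $z$ away from $\Sigma$. The symmetric part of $DX_\varphi$ is the horizontal matrix $-z\cdot D^2\varphi$.

\begin{Lm}\label{KL}
Under (\ref{F}), with $\Delta$ the Laplacian of $\R^n$,
$$\Big|\int z\cdot\Delta^{k+1}\varphi\,d\mu\Big|\le C_\varphi\,\beta\,(E+\beta^2)\:,\qquad
\Big|\int z\cdot\Delta\varphi\,d\mu\Big|\le C_\varphi\int_{B_{1/2}}(\beta\tau+|\bH|)\,d\mu\:.$$
\end{Lm}
\pf The second inequality is the first variation of area along $X_\varphi$. For the first, note that $|S\cdot DX_\varphi|\le C_\varphi\beta e$, because $S$ is symmetric.

Let $Y=\sum_{j\ge2}S_j\cdot D^jX_\varphi$. The reflection transforms $X_\varphi$ into $-X_\varphi$, so on the graph of $tu$ the function $Y$ is odd in $t$. Its linear part comes only from the term $\nabla^kP\cdot(\nabla^kP)^{\textstyle\cdot}$ in the variation of $\ell$. Since $X_\varphi=(0,\varphi)$ on $\R^n$, we get
$$Y=2t\,D^{k+1}u\cdot D^{k+1}\varphi+\mathcal O(t^3)\:.$$
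Write $D^{k+1}u\cdot D^{k+1}\varphi=(-1)^{k+1}u\cdot\Delta^{k+1}\varphi+\mathrm{div}\,w$, where $w$ is linear in $u,\ldots,D^ku$. In $w$, replace each $\partial_{i_1}\cdots\partial_{i_a}u$ by $\nabla_{i_1}\cdots\nabla_{i_a}z$, and let $W$ be the tangential projection of the resulting field. Then $\int\mathrm{div}_VW\,d\mu=0$. The function
$$Y-2(-1)^{k+1}z\cdot\Delta^{k+1}\varphi-2\,\mathrm{div}_VW$$
has weight at most $2k-1$. On the graph of $tu$ it is odd in $t$ and has no linear part. It is therefore a remainder of order $3$, and (\ref{EL}) and Lemma~\ref{rem} finish the proof. \qed

\subsection{Small energy: proof of Theorem~\ref{main} for $n\le2k$}

For admissible balls put $\sH(y,r)=r^{1-n}\int_{B_r(y)}|\bH|\,d\mu$, and
$$b(y,r)=\sup\,(s/r)^{1/2}\beta(y',s)\:,\qquad\sH^*(y,r)=\sup\,(s/r)^{1/2}\,\sH(y',s)\:.$$
The suprema are taken over admissible balls $B_s(y')\subset B_r(y)$. Thus $b\le\delta$ and $\sH\le C\delta$.

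\begin{Lm}\label{improve}
There are $\vartheta\in(0,1)$ and $\delta_0>0$ such that, under (\ref{F}) with $\delta\le\delta_0$,
$$b(y,\vartheta r)\;\le\;\tfrac12\,b(y,r)+C\,\sH^*(y,r)$$
for all admissible balls. If $\Theta\le\delta_0$ on all admissible balls, the last term can be omitted.
\end{Lm}
\pf Write $b=b(0,1)$. We claim that, for suitable $\theta$ and $\delta_0$, we have $\beta(0,\theta)\le b/4$ whenever $E\le\delta_0$ or $\sH(0,1)\le\delta_0b$.

Consider a sequence of counterexamples with $\delta_0\to0$. The varifolds converge to the unit disc of $\R^n$, so $\int_{B_{1/2}}\tau\,d\mu\to0$. Summing (\ref{planes}) over dyadic radii gives $|P_{y,s}-P_0|\le Cbs^{-1/2}$ for $y\in\Sigma\cap B_{3/4}$ and $s\le1/4$. Hence
$$|z(y)-z(y')|\le Cb\,|y-y'|^{1/2}\qquad\text{on}\quad\Sigma\cap B_{3/4}\:.$$
We extend the functions $z/b$ to $\R^m$ with the same bound, and pass to a uniform limit on $B_{3/4}$. Its restriction $v$ to $B^n_{1/4}$ satisfies $|v|\le1$ and $v(0)=0$. In both cases $\Delta^{k+1}v=0$, by Lemma~\ref{KL} with $\beta=b$. So $|v(x)-Dv(0)x|\le C_0|x|^2$ for $|x|\le1/8$, with a universal $C_0$. It follows that $\beta(0,\theta)\le(C_0\theta+o(1))b$. This proves the claim if $\theta<\min(1/8,1/(4C_0))$.

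If $\sH(0,1)>\delta_0b$, then $\beta(0,\theta)\le\theta^{-1/2}b\le C\,\sH(0,1)$. Thus $\beta(y',\theta t)\le\frac14b(y',t)+C\,\sH(y',t)$ on every admissible ball, without the last term if $\Theta(y',t)\le\delta_0$. Put $\vartheta=\theta/2$. If $B_{\theta t}(y')\subset B_{\vartheta r}(y)$, then $B_t(y')\subset B_r(y)$ and $(t/r)^{1/2}b(y',t)\le b(y,r)$. We multiply by $(2t/r)^{1/2}$ and take the supremum. \qed

\begin{Prop}\label{small}
Decrease $\delta_0$ if necessary. Assume (\ref{F}) with $\delta\le\delta_0$, and that $\Theta\le\delta_0$ on all admissible balls. Then, near $0$, the set $\Sigma$ is an analytic submanifold carrying the multiplicity $q$, and
$$|\nabla^j\bh(0)|\le C_j\min\Big\{\delta,\int_{B_1}|\bh|\,d\mu\Big\}\:.$$
\end{Prop}
\pf Lemma~\ref{improve} gives $\alpha>0$ such that $\beta(y,r)\le C\delta r^\alpha$ for $y\in\Sigma\cap B_{1/2}$ and $r\le1/2$. By (\ref{planes}) and Whitney's extension theorem, $\Sigma\cap B_{1/2}$ lies in the graph of a map $u$ with $\|u\|_{C^{1,\alpha}}\le C\delta$. Flatness and integrality force the multiplicity to be $q$. The whole graph over $B^n_{1/8}$ lies in $\Sigma$. Otherwise some disc would touch the projection of $\Sigma$ from outside, and the density at the point of contact would be at most $\frac12$.

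By finiteness of the energy, $u\in W^{k+1,2}$. On $B_r(y)$ the tilt relative to $P_{y,r}$ is at most $C\delta r^\alpha$. So Lemma~\ref{cacc} yields $\Theta(y,r/8)\le\frac14\Theta(y,r)+Cr^\alpha$ for small $r$. Hence $\Theta(y,r)\le Cr^{2\gamma}$ for some $\gamma>0$. By Lemma~\ref{boot}, $u$ is analytic and all its derivatives are bounded by universal constants in the interior.

Affine maps $l$ of small slope solve the same system as $u$. Thus $u-l$ solves a linear elliptic system whose coefficients are bounded with all their derivatives, and $|D^j(u-l)(0)|\le C_j\|u-l\|_{L^1}$. We take $l=0$, and then the affine map given by Poincar\'e's inequality. \qed

\noindent{\bf Proof of Theorem~\ref{main} for $n\le2k$.} Lemma~\ref{flat} provides (\ref{F}) on small balls. As $d\le0$, we have $\Theta(y,r)\to0$ locally uniformly in $y$ when $r\to0$. So $\Sigma\cap B_{3/4}$ is analytic by Proposition~\ref{small}. It remains to prove (\ref{est}).

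Suppose that (\ref{F}) holds, that $\Sigma$ is smooth, and that $|\bh|\le2$. Following geodesics for a length $\sqrt\delta$, we find $\tau\le C\sqrt\delta$ in $B_{1/2}$. The same holds for each admissible ball after rescaling. Lemma~\ref{cacc} and (\ref{absorb}) then give $\Theta\le C\delta^2$ on the admissible balls in $B_{1/2}$, so Proposition~\ref{small} applies there. In particular $|\bh(0)|\le C\delta<1$.

Now let $y_0$ maximise $(\frac58-|y|)|\bh(y)|$ on $\Sigma\cap B_{5/8}$. If the maximum exceeded $16$, rescaling the ball of radius $1/|\bh(y_0)|$ around $y_0$ would give $|\bh|\le2$ and $|\bh(0)|=1$. We have just excluded this. So $|\bh|\le256$ in $B_{9/16}$, and the previous paragraph, applied on balls of radius $1/128$, gives (\ref{est}). \qed

\subsection{Supercritical dimensions: proof of Theorem~\ref{main} for $n>2k$}

In this subsection $d\ge1$, $p>2k$, and (\ref{F}) holds with $\delta\le\delta_0$. Put $r_j=2^{-j}$ for $j\ge6$. We first show that flatness improves at a fixed rate, except on a set of dimension less than $d$.

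\begin{Lm}\label{bad}
There are $a>0$ and $C_1$, independent of $\delta$, such that the set
$$Z_j=\{y\in\Sigma\cap B_{1/2}\,:\,\beta(y,10r_j)>C_1\delta r_j^a\}$$
is covered by $Cr_j^{a-d}$ balls of radius $r_j$ centred in $Z_j$. Moreover
\be\label{tilt}
\tau\le C\delta\Big(1+\sum_j\mathbf 1_{Z_j}\Big)\quad\text{a.e. in }B_{1/2}\:,\qquad\int_{B_{1/4}}e'\,d\mu\le(\eta+C_\eta\delta)E+C_\eta\:.
\ee
\end{Lm}
\pf Let $\gamma=(p-2k)/(4n)$, $\rho=10r_j$ and $\rho'=\rho^{1-\gamma}$. By enlarging $C_1$ we may suppose that $\rho'<1/8$. Iterating Lemma~\ref{improve} between the radii $\rho$ and $\rho'$ gives, for some $c>0$,
$$\beta(y,\rho)\le C\delta\rho^{c\gamma}+C\sup\big\{\min(1,s/\rho)^{1/2}\,\sH(y',s)\,:\,B_s(y')\subset B_{\rho'}(y)\big\}\:.$$
The radii $s\le\rho^{1+\gamma}$ contribute at most $C\delta\rho^{\gamma/2}$. Cover $\Sigma\cap B_{1/2}$ by balls $B_{\rho'}(y_i)$ whose doubles have bounded overlap. At most $C\rho^{p-n-\gamma n}$ of them satisfy
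$$\int_{B_{2\rho'}(y_i)}|\bH|^p\,d\mu>\delta^p\rho^{n-p+\gamma n}\:.$$
If $y$ lies in one of the others and $s>\rho^{1+\gamma}$, H\"older's inequality gives $\sH(y',s)\le C\delta\rho^\gamma$. In each exceptional ball, $\Sigma$ is covered by $C\rho^{-\gamma n}$ balls of radius $r_j/2$. As $p-n-2\gamma n=2\gamma n-d$, the first assertion holds with $a=\gamma\min(c,\frac12)$.

Use a partition of unity at scale $r_j$ to glue the projections $P_{y,r_j}$, with $y$ in an $r_j$-net of $\Sigma$, into a smooth matrix field $\bar P_j$. Then $\bar P_j\to P$ almost everywhere. By (\ref{planes}), the differences $Q_j=\bar P_{j+1}-\bar P_j$ satisfy
$$|Q_j|+r_j|\nabla Q_j|\le C\beta(\cdot,10r_j)\qquad\text{on}\quad\Sigma\cap B_{1/2}\:.$$
Summing over $j$ gives the bound for $\tau$. Next let $\zeta_j$ be a cut-off function equal to $1$ on $Z_j$, supported within $r_j$ of $Z_j$, with $|D\zeta_j|\le C/r_j$. Put $\tilde P=\bar P_6+\sum_j\zeta_jQ_j$. Then $|P-\tilde P|\le C\delta\sum r_j^a\le C\delta$. Also
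$$\int_{B_{1/2}}|\nabla(\zeta_jQ_j)|^{2k}\,d\mu\le Cr_j^{-2k}\,r_j^n\,r_j^{a-d}=Cr_j^a\:,$$
so $\tilde P$ is bounded in $W^{1,2k}$. Lemma~\ref{lower} gives the bound for $e'$. \qed

Let $\psi_j$ be the uniform probability density on $B_{r_j}\subset\R^m$, and let $\phi_j=\psi_{j+1}*\psi_{j+2}*\cdots$. This is a smooth probability density supported in $\overline B_{r_j}$, with $|D^i\phi_j|\le C_ir_j^{-m-i}$ and $\phi_j=\psi_{j+1}*\phi_{j+1}$. We write $f^{(j)}=(f\mu)*\phi_j$.

For a symmetric matrix $A$, let $\Lambda(A)$ be the positive part of its largest eigenvalue. The function $\Lambda$ is convex and homogeneous, and $\Lambda(\Pi A\Pi)\le\Lambda(A)$ for every orthogonal projection $\Pi$. Set $M=S-\ell I$. By (\ref{alg}), $\Lambda(PMP)=\Os$. The next lemma removes the two projections, on average.

\begin{Lm}\label{sign}
Let $U_j=B_{1/4-r_j}$. For all $J\ge6$ and $\eta>0$,
$$\int_{U_J}\Lambda\big(M^{(J)}\big)\;\le\;(\eta+C_\eta\delta)E+C_{\eta,J}\:,$$
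where the integral is taken with respect to the Lebesgue measure of $\R^m$.
\end{Lm}
\pf For $w\in U_j$ within distance $r_j$ of $\Sigma$, choose measurably a nearest point $y_j(w)\in\Sigma$ and a projection $P_j(w)=P_{y_j(w),10r_j}$. Call $w$ {\it bad at level $j$} if $j=J$ or $y_j(w)\in Z_j$, and {\it good} otherwise. Define
$$F_j(w)=\Lambda\big(\Pi_j(w)M^{(j)}(w)\Pi_j(w)\big)\:,\qquad\Pi_j=I\ \text{ at bad points},\quad\Pi_j=P_j\ \text{ at good points}.$$
At the remaining points $M^{(j)}=0$, and we put $F_j=0$. By convexity,
\be\label{jensen}
F_j(w)\le\int\psi_{j+1}(w-w')\,\Lambda\big(\Pi_j(w)M^{(j+1)}(w')\Pi_j(w)\big)\,dw'\:,
\ee
and only points $w'\in U_{j+1}$ contribute. We compare the last factor with $F_{j+1}(w')$.

{\it If $w'$ is bad}, it is at most $F_{j+1}(w')$.

{\it If $w$ and $w'$ are both good}, then $|P_j(w)-P_{j+1}(w')|\le C\delta r_j^a$ by (\ref{planes}). The excess is at most $C\delta r_j^ae^{(j+1)}(w')$.

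{\it If $w$ is bad and $w'$ is good}, put $N'=I-P_{j+1}(w')$. As $\ell\ge0$, the excess is at most $2|S^{(j+1)}(w')N'|$. For unit vectors $v$ and $v'=N'v'$, insert in (\ref{EL}) the field
$$X(y)=\phi_{j+1}(w'-y)\,\big(v'\cdot(y-y_{j+1}(w'))\big)\,v\:.$$
Since $w'$ is good, the linear factor is at most $C\delta r_j^{1+a}$ on $\Sigma\cap\mathrm{spt}\,X$. Hence
$$|S^{(j+1)}(w')N'|\le Cr_j^{-m}\int_{B_{r_{j+1}}(w')}\Big(\delta r_j^ae+\sum_{i=1}^kr_j^{-i}e^{1-i/2k}\Big)d\mu\:.$$
For $j>J$ the balls occurring here lie within $3r_j$ of $Z_j$. By Lemma~\ref{bad}, that neighbourhood has $\mu$-measure at most $Cr_j^{2k+a}$. For $j=J$ we simply use $\mu(B_1)\le C$.

Integrating (\ref{jensen}) and using H\"older's inequality, we obtain
$$\int_{U_j}F_j\;\le\;\int_{U_{j+1}}F_{j+1}+C\delta r_j^aE+C_Jr_j^{a/2k}(1+E)^{1-1/2k}\:.$$
These errors are summable in $j$. Finally, by convexity again,
$$\int_{U_j}F_j\le\int_{B_{1/4}}\ \sup_{w\in U_j,\ |w-y|\le r_j}\Lambda\big(\Pi_j(w)M(y)\Pi_j(w)\big)\,d\mu(y)\:.$$
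By the Borel--Cantelli lemma, almost every $y$ is farther than $2r_j$ from $Z_j$ for all large $j$. For such $j$ all the points $w$ in the supremum are good, and $P_j(w)\to P(y)$ uniformly in $w$. By dominated convergence, $\limsup\int_{U_j}F_j\le\int_{B_{1/4}}\Lambda(PMP)\,d\mu$. We conclude with $\Lambda(PMP)=\Os$, (\ref{tilt}) and Young's inequality. \qed

We can now prove the asymptotic monotonicity formula. Its essential feature is that the multiplicative constant does not depend on $\theta$.

\begin{Prop}\label{mono}
For each $\theta\in(0,1/8)$ there are $\delta_1$ and $K$ such that, if $\delta\le\delta_1$, then
$$\Theta(y,\theta r)\;\le\;2\cdot4^d\,\Theta(y,r)+K\qquad\text{for all admissible balls.}$$
\end{Prop}
\pf Otherwise there are varifolds $V_i$ satisfying (\ref{F}) with $\delta_i\to0$ and $\Theta_i(0,\theta)>2\cdot4^dE_i+i$. In particular $E_i\to\infty$. Along a subsequence, as measures in $B_{1/4}$,
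$$E_i^{-1}\ell\,\mu_i\rightharpoonup\nu\:,\qquad E_i^{-1}S\,\mu_i\rightharpoonup T\:.$$
By (\ref{tilt}), the terms $e'$ and $\Os$ vanish in this limit. So $E_i^{-1}e\,\mu_i\rightharpoonup2\nu$ and $\mathrm{tr}\,T=d\,\nu$. The terms of (\ref{EL}) with $j\ge2$ are $\mathcal O(E_i^{1-1/2k})$, so $\mathrm{div}\,T=0$. By Lemma~\ref{sign}, $(T-\nu I)*\phi_J\le0$ in $U_J$ for every $J$. Hence $T\le\nu I$.

Test $\mathrm{div}\,T=0$ with $f(|y|)\,y$, where $f\ge0$ is non-increasing and compactly supported in $[0,1/4)$. We get
$$\int\big(d\,f(|y|)+|y|f'(|y|)\big)\,d\nu\le0\:.$$
This says that $\rho^{-d}\nu(B_\rho)$ is non-decreasing. Therefore
$$\limsup\frac{E_i(B_\theta)}{E_i}\le2\nu(\overline B_\theta)\le2(4\theta)^d\nu(B_{1/4})\le(4\theta)^d\:,$$
which is a contradiction. \qed

\noindent{\bf Proof of Theorem~\ref{main} for $n>2k$.} By Lemma~\ref{flat}, (\ref{F}) holds after rescaling $B_{1/8}(y)$, for any $y\in\Sigma\cap B_{1/2}$. Fix $\theta<1/8$ with $2\cdot4^d\le\theta^{-a/2}$, and let $\delta\le\delta_1$. Iterating Proposition~\ref{mono} gives
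$$E(B_{r_j}(y'))\le Cr_j^{d-a/2}(1+E)\qquad\text{for}\quad y'\in\Sigma\cap B_{1/2}\:.$$
By Lemma~\ref{bad}, it follows that $E(Z_j)\le Cr_j^{a/2}(1+E)$. Then (\ref{tilt}) gives
$$\int_{B_{1/2}}\tau e\,d\mu\le C\delta(1+E)\:.$$
Inserting this in Lemma~\ref{cacc}, we find $E(B_{1/8})\le(\eta+C_\eta\delta)E+C_\eta\delta$. The same holds on every admissible ball after rescaling. We choose $\eta$, and then $\delta$, small. By (\ref{absorb}), $\Theta\le C\delta\le\delta_0$ on all admissible balls in $B_{1/2}$. Proposition~\ref{small} completes the proof. \qed

\subsection{Proofs of the corollaries}

We return to the original normalisation of $\mu$.\medskip

\noindent{\bf Proof of Corollary~\ref{cor1}.} If $\bH\in L^n_{loc}$, then (\ref{morrey}) holds on all sufficiently small balls around a given point, after rescaling. For (i), take an open set meeting $\Sigma$. Let $q$ be the least multiplicity attained there on a set of positive measure. Theorem~\ref{main} applies around any point of density $q$ in that open set.

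For (ii), blow up along radii realising the lower density, and take a tangent cone of the stationary limit. This gives radii $r_i\to0$ along which $V$ converges to a stationary integral cone $\mathbf C$ of density less than $2$. The cone is non-zero, by the lower mass bound in the proof of Lemma~\ref{flat}. Apply (\ref{ibp}) to functions $f(y,P)$, as in \cite{Hut}. The rescaled $L^1$ norm of $\bh$ tends to zero, so $\int PD_yf(y,P)\,d\mathbf C=0$.

Hence the part of $\mathbf C$ whose tangent planes lie in a given Borel set is again a stationary integral cone. It is zero or has density at least $1$. So only one tangent plane occurs, and $\mathbf C$ is that plane with multiplicity one, by the constancy theorem. Thus (\ref{mass}) holds at scale $r_i$ with $q=1$. \qed

\noindent{\bf Proof of Corollary~\ref{cor2}.} In all cases $d\bp\in\mathrm{VMO}\cap L^\infty$ and $\bH\in L^n$. On small balls, $d\bp$ is close in every $L^s$ mean to a uniformly injective matrix. By Morrey's inequality, $\bp$ is a bi-Lipschitz embedding near each point, and the image has density one.

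This image has finite energy, by the Gagliardo--Nirenberg inequalities. It is critical, because the variations $X\circ\bp\in W^{k+1,2}\cap W^{1,\infty}$ can be approximated by mollification. Theorem~\ref{main} gives analyticity.

If $|\bh|\le2$ on a unit geodesic ball, a piece of definite size around its centre is a graph to which the theorem applies. So $|\nabla^j\bh|\le C_j\|\bh\|_{L^n}$ at the centre. For small $\eps_0$ this excludes $|\bh|=1$ at the centre. The point selection used for $n\le2k$ therefore gives $|\bh|\le C/r$ on $\mathcal B_{3r/4}$, and the estimate follows. \qed

\appendix
\renewcommand{\theLm}{A.\arabic{Lm}}
\section{Appendix}

\subsection{Notational conventions and calculus on varifolds}

Balls $B_r(y)$ are open balls of $\R^m$, and $B^n_r$ denotes a ball of $\R^n$. The volume of $B_1^n$ is $\omega_n$. Tensors are written in ambient components, with summation over repeated indices, and $\bH=\frac1n\mathrm{tr}\,\bh$.

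For Sobolev functions on $V$, the product and chain rules hold by approximation, and $\nabla f=0$ almost everywhere on $\{f=0\}$. For compactly supported $f$ with $f\bH$ integrable,
\be\label{ibp}
\int(\nabla f+nf\bH)\,d\mu=0\:.
\ee
We use the following theorem of Menne \cite{Men1}. An integral varifold of locally bounded first variation is covered almost everywhere by countably many $C^2$ submanifolds, whose mean curvature agrees almost everywhere with $\bH$. By locality, $\nabla P$ also agrees with theirs. In particular $\bh$ is symmetric, and $\int\mathrm{div}_VW\,d\mu=0$ for compactly supported tangential fields $W$.

Put $c_{abc}=\nabla_aP_{bc}-\nabla_bP_{ac}$. The symmetry of $\bh$ means that $c_{abc}$ is tangential in its last index. So, for smooth $g$,
\be\label{comm}
\nabla_a\nabla_bg-\nabla_b\nabla_ag=c_{abc}\nabla_cg\:.
\ee
By (\ref{ibp}) and density, for $g\in W^{1,2}_{loc}$ and compactly supported $f\in W^{1,2}\cap L^{2k/(k-1)}$,
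\be\label{jac}
\int(\nabla_af\,\nabla_bg-\nabla_bf\,\nabla_ag)\,d\mu=-\int f\,(nH_a\nabla_bg-nH_b\nabla_ag+c_{abc}\nabla_cg)\,d\mu\:.
\ee
Consequently (\ref{comm}) holds whenever $g$ and $\nabla g$ belong to $W^{1,2}_{loc}$.

\begin{Lm}\label{jets}
Let $V$ have finite energy. At almost every $y$, the tuple $(P,\nabla P,\ldots,\nabla^kP)$ equals that of some smooth submanifold through $y$.
\end{Lm}
\pf Suppose that a polynomial graph over the tangent plane matches $V$ at $y$ up to order $j-1$. Both objects satisfy $P^2=P=P^T$, $N\nabla=0$, the symmetry of $\bh$, (\ref{comm}), and the derivatives of these identities. Let $D_{a_1\ldots a_jbc}$ be the difference of the two tensors $\nabla^jP$. By those identities it is tangential and symmetric in $a_1,\ldots,a_j$. It is symmetric and block off-diagonal in $b,c$. Its block with $c$ normal is symmetric in $a_j,b$. It is therefore given by a normal-valued symmetric $(j+1)$-form, and we remove it by adding a homogeneous polynomial of degree $j+1$. \qed

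\begin{Lm}\label{normal}
Up to a positive factor, each Lagrangian in (\ref{energy}) has the same critical varifolds as some $\ell+R$. Here $R$ is an $O(m)$-invariant polynomial of weight $2k$ whose monomials each contain a factor $\nabla^jP$ with $1\le j<k$.
\end{Lm}
\pf Let $A_{Kb}$ be the components of $\nabla_\perp^{k-2}\bh$, where $b$ is the last argument and $K$ collects the other indices. Put
$$\mathcal J=\nabla_aA_{Kb}\,\nabla_bA_{Ka}-\nabla_bA_{Kb}\,\nabla_aA_{Ka}\:.$$
At a point of a graph where $Du=0$, the part of $\mathcal J$ that is quadratic in $D^{k+1}u$ equals $|D^{k+1}u|^2-|D^{k-1}\Delta u|^2$. By Lemma~\ref{jets}, both $|\nabla_\perp^{k-1}\bh|^2$ and $n^2|\nabla_\perp^{k-1}\bH|^2+\mathcal J$ therefore have the required form. Apply (\ref{jac}) with $f=\chi A_{Kb}$ and $g=A_{Ka}$. This writes $\int\chi\mathcal J\,d\mu$ as $\int\chi R'\,d\mu$ plus terms containing $\nabla\chi$, where $R'$ is of the same type as $R$. If $\chi=1$ near the support of a deformation, the latter terms do not change under it. \qed

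\subsection{Interpolation estimates}\label{interp}

We assume (\ref{F}) and keep the notation $z,\tau,\beta$. Let $\kappa=\sum_{j=1}^k|\nabla^jP|^{1/j}$, so that $\kappa^{2k}$ is comparable to $e$. Give $\kappa$ the weight $1$, and give $|z|$ and $\tau$ the weight $0$. A {\it remainder of order $l$} is a function bounded on $\Sigma\cap B_{1/2}$ by a constant times a finite sum of products
$$f_1\cdots f_l\,\kappa^s\qquad\text{of total weight at most }2k-1\:,$$
where $s\ge0$ and each $f_i$ is one of $|z|,\tau,|\nabla P|,\ldots,|\nabla^kP|$.

\begin{Lm}\label{rem}
(i) Let $Y$ be a polynomial in $P,\ldots,\nabla^kP$ of weight at most $2k-1$, with coefficients smooth in $y$. If $Y=\mathcal O(t^l)$ on the graph of $tu$ for every smooth $u$, then $Y$ is a remainder of order $l$.\\
(ii) If $Y$ is a remainder of order $3$, then $\int_{B_{1/2}}|Y|\,d\mu\le C\beta(E+\beta^2)$.\\
(iii) If $Y$ is a remainder of order $2$, then $\int_{B_{1/2}}|Y|\,d\mu\le\eta E+C_\eta\beta^2$.\\
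The constants depend also on the constant in the bound for $Y$.
\end{Lm}
\pf (i) Where $\tau\ge\frac12$, we insert factors $\tau$. Elsewhere Lemma~\ref{jets} lets us work on a graph over $\R^n$. There $Y$ is a polynomial in $D^2u,\ldots,D^{k+1}u$ with coefficients smooth in $(x,u,Du)$. By hypothesis, the coefficient of a monomial of degree $i<l$ is $\mathcal O((|u|+|Du|)^{l-i})$. Finally, $|Du|\le C\tau$, and $D^{j+1}u$ is bounded by products of the $|\nabla^iP|$ of total weight $j$.

For (ii) and (iii), set $G_0=z/\beta$ and $G_i=\nabla^{i-1}(P-P_0)/\beta$ for $1\le i\le k+1$. Put $\lambda=1+\sum_{i\ge1}|G_i|^{1/i}$ and $\sigma=2k+2$. We claim the Gagliardo--Nirenberg inequality
\be\label{GN}
\int_{B_{1/2}}\lambda^\sigma\,d\mu\le C(1+E/\beta^2)\:.
\ee
Let $\chi$ be a cut-off function in $B_1$, equal to $1$ on $B_{1/2}$. Put $I_i=\int\chi^\sigma|G_i|^{\sigma/i}d\mu$, $J_i=(1+I_i)^{i/\sigma}$ and $J_0=1$. For $1\le i\le k$, the norms $|G_i|$ and $|\nabla G_{i-1}|$ are comparable, and $|\nabla^2G_{i-1}|\le C|G_{i+1}|$. One integration by parts gives
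$$I_i\le C\int\chi^\sigma|G_{i-1}||G_i|^{\sigma/i-2}|G_{i+1}|\,d\mu+C\int\chi^{\sigma-1}|G_{i-1}||G_i|^{\sigma/i-1}\,d\mu\:.$$
By H\"older's inequality and $|G_0|\le1$, we get $J_i^2\le CJ_{i-1}(J_{i+1}+J_i)$. So the ratios $\rho_i=J_i/J_{i-1}$ satisfy $\rho_i\le C(1+\rho_{i+1})$, whence $J_i\le C(1+\rho_i)^i$. If $\rho_i$ is larger than a suitable constant, all later ratios are at least $c\rho_i$, and $J_{k+1}\ge cJ_i^{(k+1)/i}$. In either case $I_i\le C(1+I_{k+1})$, which proves (\ref{GN}).

Now let $Y=f_1\cdots f_l\kappa^s$ have weight $\omega\le2k-1$. A factor $f_i$ of weight $j$ is bounded by $C\min(\kappa^j,\beta\lambda^{j+1})$. If $\beta\lambda\le1$, then $\kappa\le C\lambda$, and $Y\le C\beta^l\lambda^{\omega+l}$. If $\beta\lambda>1$, we use $Y\le C\kappa^\omega$, as follows.

For $l=3$, either $\beta\kappa\ge1$ and $Y\le C\beta\kappa^{2k}$, or $\kappa<\lambda$ and $Y\le C\beta^3\lambda^{\omega+3}$. Thus $Y\le C(\beta e+\beta^3\lambda^\sigma)$ everywhere, and (ii) follows from (\ref{GN}).

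For $l=2$, we have $C\kappa^\omega\le\eta e+C_\eta\beta^2\lambda^2$ when $\beta\lambda>1$. Thus $Y\le\eta e+C_\eta\beta^2\lambda^{\sigma-1}$ everywhere, and (iii) follows from (\ref{GN}) and Young's inequality. \qed

\begin{Lm}\label{lower}
If $\tilde P\in W^{1,2k}$ is a matrix field with $|P-\tilde P|\le C$ in $B_{1/2}$, then
$$\int_{B_{1/4}}e'\,d\mu\le\eta E+C_\eta\Big(\beta^2+\int_{B_{1/2}}\big(|P-\tilde P|\,e+|\nabla\tilde P|^{2k}\big)\,d\mu\Big)\:.$$
\end{Lm}
\pf Let $\chi$ be a cut-off function in $B_{1/2}$, equal to $1$ on $B_{1/4}$, and let $I_j=\int\chi^{2k}|\nabla^jP|^{2k/j}d\mu$. In $I_1$, write one factor $\nabla P$ as $\nabla(P-\tilde P)+\nabla\tilde P$, and integrate the first term by parts. This gives
$$I_1\le C\int_{B_{1/2}}\big(|P-\tilde P|\,e+|\nabla\tilde P|^{2k}+|\nabla P|^{2k-1}\big)\,d\mu\:.$$
For $1<j<k$, integration by parts and Young's inequality give
$$I_j\le\eta E+C_\eta I_{j-1}+C\int_{B_{1/2}}|\nabla^{j-1}P|\,|\nabla^jP|^{2k/j-1}\,d\mu\:.$$
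The last term in each integrand is a remainder of order $2$. We conclude by Lemma~\ref{rem} and induction on $j$. \qed

\subsection{Higher regularity}

The last step is a Campanato iteration, of the kind used for polyharmonic maps in \cite{GS}. We write $\langle f\rangle_r$ for the mean of $f$ over a ball of radius $r$ in $\R^n$.

\begin{Lm}\label{boot}
Let $u\in W^{k+1,2}\cap C^{1,\alpha}(B^n_1)$ have small $C^{1,\alpha}$ norm and a critical graph. Suppose that $\langle e\rangle_r\le Kr^{2(\gamma-k)}$ on all balls, for some $\gamma>0$. Then $u$ is analytic. Its derivatives have interior bounds depending only on their order and on $K,\gamma,\alpha,n,m,L$.
\end{Lm}
\pf Here $e$ and $e'$ are comparable to the sums of the $|D^{j+1}u|^{2k/j}$ over $1\le j\le k$ and over $1\le j<k$. Vertical variations give
$$\int\big(A(Du)D^{k+1}u+G\big)\cdot D^{k+1}\varphi+\sum_{i=1}^k\int f_i\cdot D^{k+1-i}\varphi=0\:.$$
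The matrix $A(Du)$ is close to the identity. The term $G$ depends smoothly on $Du,\ldots,D^ku$. Moreover $|G|^2\le Ce'$ and $|f_i|\le Ce^{(k+i)/2k}$.

We may take $\gamma<k$ and not an integer. Let $I_i$ be the integral operator with kernel $|x-x'|^{i-n}$, and $\mathcal M$ the maximal operator. We use Hedberg's inequality \cite{Hed,Ada}: if $g\ge0$ is supported in the unit ball and $\langle g\rangle_r\le r^{-s}$ on all balls with $r\le 1$, where $s>i$, then $I_ig\le C(1+\mathcal Mg)^{1-i/s}$ in the unit ball. If $s<i$, then $I_ig$ is bounded.

We first apply this to $g=|D^{k+1}u|$, with $s=k-\gamma$. By Sobolev's representation formula, $D^{j+1}u$ is locally bounded for $j<\gamma$. For $\gamma<j<k$ it is bounded by $C(1+\mathcal Mg)^{(j-\gamma)/(k-\gamma)}$. The maximal theorem then gives
\be\label{low}
\langle e'\rangle_r\le C\big(1+r^{2(\gamma k/(k-1)-k)}\big)\:.
\ee
This uses only the bound on $\langle|D^{k+1}u|^2\rangle_r$. Next we apply the rescaled inequality to $g=|f_i|\mathbf 1_{B_r}$, with $s$ slightly below $k+i$. Since $2(1-i/s)<2k/(k+i)$, the maximal theorem gives
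$$\big\langle I_i(|f_i|\mathbf 1_{B_r})^2\big\rangle_r\le Cr^{2(\gamma(1+i/k)-k)}\:.$$
As $|D^{k+1-i}\varphi|\le CI_i|D^{k+1}\varphi|$, this controls the terms $f_i$ for all $\varphi\in W_0^{k+1,2}(B_r)$.

Let $v\in u+W^{k+1,2}_0(B_r)$ solve the homogeneous system with $A$ frozen at the centre of $B_r$. Testing with $u-v$ yields
$$\big\langle|D^{k+1}(u-v)|^2\big\rangle_r\le Cr^{2(\gamma'-k)}\:,\qquad\gamma'=\min\{k,\ \gamma+\alpha,\ \gamma(1+1/k)\}\:.$$
The interior estimates for $v$, Campanato's iteration lemma \cite{GM} and (\ref{low}) now improve $\gamma$ to any number below $\gamma'$, on a smaller ball. After finitely many steps $\gamma$ is as close to $k$ as we wish. Then $D^ku$ and $G$ are H\"older continuous. Repeating the comparison with the central value of $G$ subtracted, we obtain a positive power of $r$. So $D^{k+1}u$ is H\"older continuous. Schauder estimates give the bounds on all derivatives. Smooth solutions of analytic elliptic systems are analytic \cite{Mor}. \qed

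\end{document}
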